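\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\PW}{\mathcal{PW}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\mdim}{mdim}

\title{Stationary point processes are uniqueness sets\\ at the critical intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every ergodic stationary point process of critical intensity is almost surely a uniqueness set for the Paley--Wiener space, and likewise for the Fock and Bergman spaces of one variable. For tail trivial processes we find the exact threshold in every dimension and for every spectrum: if such a process on $\R^d$ or $\Z^d$ has intensity $\rho$ and $\mu$ is any finite measure, then the random exponentials are complete in $L^2(\mu)$ if and only if $|\{d\mu/d\xi>0\}|\le\rho$, and otherwise they form a minimal system. The analogous statement holds for Fock and Bergman spaces of several variables. We also show that every ergodic process of intensity one in the plane has excess at least one in the Fock space, and that the Ginibre process has excess exactly one.
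\end{abstract}

\section{Introduction}
\subsection{Random configurations at the critical intensity}

Let $H$ be a space of continuous functions. A set $X$ is a \textit{uniqueness set} for $H$ if no nonzero element of $H$ vanishes on $X$. We call $X$ \textit{free} for $H$ if for each $y\in X$ some element of $H$ vanishes on $X\setminus\{y\}$ but not at $y$. In a reproducing kernel Hilbert space, these properties mean that the kernels at the points of $X$ form a complete system and a minimal system, respectively. The \textit{excess} of a uniqueness set is the supremum of the number of points that can be deleted without losing uniqueness.

We consider the \textit{Paley--Wiener space} $\PW$ of functions $\int_{-1/2}^{1/2}h(\xi)e^{2\pi ix\xi}d\xi$ with $h\in L^2$, the \textit{Fock spaces} $\F_\alpha$, $\alpha>0$, and the \textit{Bergman spaces} $\A_s$, $s>-1$. The last two consist of the holomorphic functions on $\C^d$ and on the unit ball $\B^d$ for which, respectively,
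\[
\int_{\C^d}|f(z)|^2e^{-\pi\alpha|z|^2}dm(z)<\infty,\qquad \int_{\B^d}|f(z)|^2(1-|z|^2)^sdv(z)<\infty .
\]
Here $m$ is Lebesgue measure and $v$ is the volume normalized by $v(\B^d)=1$. We write $\F=\F_1$.

In one variable, the uniqueness problem for a random set is governed by its density unless that density is critical; see Seip and Ulanovskii \cite{SU} and Chistyakov, Lyubarskii and Pastur \cite{CLP}. At the critical density a single point can change the answer: $\Z$ is a uniqueness set for $\PW$ and $\Z\setminus\{0\}$ is not. Chistyakov and Lyubarskii \cite{CL} treated a class of independent perturbations of the lattice. The basic processes of random matrix theory came next.

\begin{theorem}[Ghosh \cite{Ghosh}]\label{ghosh}
Almost surely, the sine process is a uniqueness set for $\PW$, and the Ginibre process of intensity one is a uniqueness set for $\F$.
\end{theorem}

Lyons \cite{Lyons} in the discrete case, and Bufetov, Qiu and Shamov \cite{BQS} in general, proved the corresponding statement for a determinantal process and the range of its own projection kernel. Lyons and Zhai \cite{LyonsZhai} treated zeros of Gaussian analytic functions, and Jones \cite{Jones} treated orbits of Fuchsian groups in Bergman spaces. Bufetov \cite{BufetovA} showed that the sine process has excess one, and this was recently extended to every temperature.

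\begin{theorem}[Bourgade, Sodin, Zeitouni \cite{BSZ}]
For every $\beta>0$, the sine-$\beta$ process almost surely has excess $\lfloor\sqrt{2/\beta}\rfloor$ in $\PW$.
\end{theorem}

Gorbunov \cite{Gorbunov} gave a second proof for non-integer $\sqrt{2/\beta}>1$, which also covers a range of Bernstein spaces, and Bufetov \cite{BufetovB} gave sufficient conditions for uniqueness in terms of moments of the random Euler product.

These arguments use an exact structure of the process or quantitative information on its fluctuations. We show that, for uniqueness, stationarity is enough.

\subsection{Statement of results}

The phase space $M$ is $\R^d$, $\Z^d$ or $\C^d$ with the group $G$ of translations, or $\B^d$ with the group $G$ of holomorphic automorphisms. The invariant measure $m$ is Lebesgue or counting measure in the first three cases and $(1-|z|^2)^{-d-1}dv$ in the last. A \textit{stationary process} is a random locally finite set $X\subset M$ with $G$-invariant law. Its \textit{intensity} $\rho$ is defined by $\E\#(X\cap A)=\rho\, m(A)$, and we always assume $0<\rho<\infty$. The critical intensities are
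\begin{equation}\label{eq:D}
D(\PW)=1,\qquad D(\F_\alpha)=\alpha^d,\qquad D(\A_s)=\frac{\Gamma(d+s+1)}{d!\,\Gamma(s+1)}.
\end{equation}

\begin{theorem}\label{one}
Let $d=1$ and let $H$ be $\PW$, $\F$ or $\A_s$. Let $X$ be an ergodic stationary process of intensity $\rho$ on $\R$, $\C$ or the disc, respectively. If $\rho\ge D(H)$, then $X$ is almost surely a uniqueness set for $H$. If $\rho<D(H)$, then almost surely it is not.
\end{theorem}

For disconnected spectra and in higher dimensions, density alone does not decide uniqueness. Landau's density conditions \cite{LandauB} concern stable sampling and interpolation, and they are only necessary. A uniqueness set can be much sparser than they prescribe \cite{LandauA}, and a very dense set can lie in the zero set of a function. Nevertheless, Landau's density turns out to be the exact threshold for a large class of random sets.

A process is \textit{tail trivial} if every event that is determined by the configuration outside each bounded set has probability $0$ or $1$. A tail trivial stationary process is mixing, hence ergodic. Examples are Poisson and Bernoulli processes, extremal Gibbs measures, determinantal processes with Hermitian kernels \cite{Lyons,BQS}, and the sine-$\beta$ process for every $\beta>0$ \cite{AS}.

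Let $M=\R^d$ or $\Z^d$, and let $\mu$ be a nonzero finite positive measure on the dual group $\R^d$ or $\R^d/\Z^d$. Write $\mu=w\,d\xi+\nu$ with $\nu$ singular, and set
\[
\sigma(\mu)=|\{\xi:w(\xi)>0\}|\in[0,\infty].
\]

\begin{theorem}\label{spectra}
Let $X$ be a tail trivial stationary process of intensity $\rho$ on $\R^d$ or $\Z^d$. Consider the system $\{e^{2\pi ix\cdot\xi}\}_{x\in X}$ in $L^2(\mu)$.
\begin{itemize}
\item If $\sigma(\mu)\le\rho$, then the system is almost surely complete.
\item If $\sigma(\mu)>\rho$, then the system is almost surely minimal and incomplete.
\end{itemize}
In particular, for every measurable set $S$ of finite measure, the system is almost surely complete in $L^2(S)$ if and only if $|S|\le\rho$.
\end{theorem}

Thus the integers retained by independent coin tosses with success probability $p$ give a complete system in $L^2(S)$, for any fixed measurable $S\subset\R/\Z$ with $|S|=p$. Lyons \cite{Lyons} proved this for a determinantal process built from $S$. Likewise, Theorem \ref{ghosh} remains true for the sine process, and for every sine-$\beta$ process, when the interval is replaced by any set of measure one. In the language of prediction theory, a mean-square continuous stationary field with spectral measure $\mu$, independent of $X$, can be linearly recovered from its values on $X$ exactly when $\sigma(\mu)\le\rho$.

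The exceptional null set in Theorem \ref{spectra} may depend on $\mu$. Specially constructed deterministic sets that serve many spectra at once are studied in \cite{OU,MM,BFLT}.

\begin{remark}
Mixing cannot replace tail triviality in Theorem \ref{spectra}. Take a real stationary Gaussian process whose spectral density is the indicator of $\{1-\delta\le|\xi|\le1+\delta\}$, with $\delta$ small. Its zeros form a mixing process, of intensity at least $2-2\delta$ by the Kac--Rice formula. Its product with a Schwartz function with spectrum in $[-\delta,\delta]$ is square integrable, vanishes at these zeros, and has spectrum of measure at most $8\delta$.
\end{remark}

\begin{theorem}\label{several}
Let $d\ge1$, let $H$ be $\F$ or $\A_s$, and let $X$ be a tail trivial stationary process of intensity $\rho$ on $\C^d$ or $\B^d$, respectively. If $\rho\ge D(H)$, then $X$ is almost surely a uniqueness set for $H$. If $\rho<D(H)$, then almost surely $X$ is free for $H$ and is not a uniqueness set.
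\end{theorem}

Our last result concerns the excess. The Bernstein space $\mathcal B^p$ consists of the entire functions of exponential type at most $\pi$ that lie in $L^p(\R)$. Put
\[
G_X(z)=\lim_{R\to\infty}\prod_{x\in X,\ |x|\le R}\Bigl(1-\frac zx\Bigr)
\]
whenever the limit exists locally uniformly.

\begin{theorem}\label{excess}
Let $X$ be an ergodic stationary process of intensity one. The following statements hold almost surely.
\begin{enumerate}
\item[(a)] If $M=\R$, then $X$ is a uniqueness set for $\mathcal B^p$ for all $0<p<\infty$. Deleting $j$ points destroys uniqueness for $\mathcal B^p$ if and only if $G_X$ exists and $(1+|t|)^{-j}G_X(t)\in L^p(\R)$.
\item[(b)] If $M=\C$, then $X\setminus\{x\}$ is a uniqueness set for $\F$ for every $x\in X$.
\item[(c)] If $X$ is the Ginibre process, then deleting any two points destroys uniqueness for $\F$. Hence its excess equals one.
\end{enumerate}
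\end{theorem}

Part (a) shows that, for ergodic processes of intensity one, the growth hypotheses in the excess criteria of \cite{BufetovB,BSZ,Gorbunov} can be dropped when $p<\infty$. Part (b) extends the theorem of Perelomov \cite{Perelomov} on the von Neumann lattice, whose excess is one, to all ergodic processes. It agrees with the formula of Borichev and Sodin for Gaussian perturbations of the lattice, announced in \cite{BSZ}. For the Ginibre process, Theorem \ref{ghosh} and a remark in \cite{BufetovA} had placed the excess between $0$ and $3$.

The proofs measure the space of functions vanishing on $X$ by its von Neumann dimension. Using this dimension to prove \emph{incompleteness} below the critical density is a known idea; see Rieffel \cite{Rieffel} and Jones \cite{Jones} for lattices, and Enstad and Raum \cite{ER} for related density theorems on irregular sets. We obtain the converse from two observations. First, non-uniqueness is an open condition: it survives the addition of a sparse Poisson process or a small reduction of the spectrum. Second, if the space may be slightly enlarged, then the common zero set of the functions vanishing on all but finitely many points of $X$ is a stationary tail-measurable set that controls minimality.

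\section{Proof of Theorems \ref{one}, \ref{spectra} and \ref{several}}

Let $B(x,r)$ be the closed ball in the Euclidean metric or, on $\B^d$, in the Bergman metric, and put $B_r=B(0,r)$.

An \textit{invariant space} is a separable Hilbert space $H$ of functions on $M$ with two properties. It has reproducing kernels $k_x$ that depend continuously on $x$, and each $g\in G$ acts on it by a unitary operator $U_gf=c_g\cdot(f\circ g^{-1})$, where $c_g$ is a function of modulus one. We say that $H$ is of \textit{$L^2$ type} if its norm is that of $L^2(m)$. In that case we set $D(H)=\|k_0\|^2$.

After multiplication by $e^{-\pi\alpha|z|^2/2}$ and by $(1-|z|^2)^{(d+s+1)/2}$, which does not affect zeros, $\F_\alpha$ and $\A_s$ become invariant spaces of $L^2$ type. The standard formulas for their kernels give \eqref{eq:D}. For $M=\R^d$ or $\Z^d$ we use the invariant spaces
\[
\cE_\mu=\Bigl\{f(x)=\int h(\xi)e^{2\pi ix\cdot\xi}d\mu(\xi):\ h\in L^2(\mu)\Bigr\},\qquad \|f\|=\|h\|_{L^2(\mu)} .
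\]
The system in Theorem \ref{spectra} is complete if and only if $X$ is a uniqueness set for $\cE_\mu$, and minimal if and only if $X$ is free for $\cE_\mu$. If $\mu\le C\mu'$, then $\cE_\mu\subset\cE_{\mu'}$. For $\mu=\I_Sd\xi$ we write $\cE_\mu=\PW_S$. This space is of $L^2$ type, and $D(\PW_S)=|S|$.

Let $\omega$ be a stationary process or a pair of independent stationary processes. A closed subspace $V_\omega\subset H$ is \textit{equivariant} if its orthogonal projection $P_V$ depends measurably on $\omega$ and $V_{g\omega}=U_gV_\omega$. For $H$ of $L^2$ type, define the \textit{mean dimension}
\[
\mdim V=\E\|P_Vk_0\|^2=\E\sup\{|f(0)|^2:f\in V,\ \|f\|\le1\}.
\]
It is monotone in $V$ and does not depend on the ambient space. If $\mdim V=0$, then by stationarity $P_Vk_x=0$ almost surely for all $x$ in a countable dense set, so $V=0$ almost surely. For a configuration $Y$, put
\[
V(Y)=\{f\in V:f|_Y=0\}.
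\]
Thus $X$ is almost surely a uniqueness set for $H$ exactly when $\mdim H(X)=0$.

\begin{proposition}\label{rank}
Let $H$ be of $L^2$ type and let $V_\omega\subset H$ be equivariant.
\begin{enumerate}
\item[(a)] If $Y$ is a stationary process of intensity $\rho$ independent of $\omega$, then $\mdim V(Y)\ge\mdim V-\rho$.
\item[(b)] If a stationary process $Y$ of intensity $\rho$ is almost surely free for $H$, then $\mdim H(Y)=D(H)-\rho$. In particular, $\rho\le D(H)$.
\item[(c)] If $H=\PW_S$ and $S_0\subset S$, then $\mdim(V\cap\PW_{S_0})\ge\mdim V-|S\setminus S_0|$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{singular}
Let $\nu$ be a finite singular measure.
\begin{enumerate}
\item[(a)] No stationary process is almost surely free for $\cE_\nu$.
\item[(b)] A measurable family of contractions $J_\omega:\cE_\nu\to\PW_S$ with $J_{g\omega}U_g=U_gJ_\omega$ vanishes almost surely.
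\end{enumerate}
\end{proposition}

Both propositions are proved in Section \ref{sec:dim}. Proposition \ref{rank}(a) with $V=H$, together with ergodicity, already shows that an ergodic process with $\rho<D(H)$ is almost surely not a uniqueness set for $H$.

Call a sequence $H_1,H_2,\dots$ of invariant spaces \textit{flexible} if the following holds. Whenever $f\in H_n$, $f(y)\ne0$ and $x\ne y$, some $H_l$ contains a function that vanishes at $x$ and at all zeros of $f$, but not at $y$.

\begin{lemma}\label{tail}
Let $(H_n)$ be flexible and let $X$ be stationary and tail trivial. Suppose that $H_1(X)\ne0$ with positive probability. Then almost surely, for every $y\in X$, some function in $\bigcup_nH_n$ vanishes on $X\setminus\{y\}$ but not at $y$.
\end{lemma}

Lemma \ref{tail} is proved in Section \ref{sec:tail}.

\subsection{One variable: proof of Theorem \ref{one}}

It suffices to show that $\mdim H(X)>\varepsilon>0$ implies $\rho\le D(H)-\varepsilon$.

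Let $\Pi$ be a Poisson process of intensity $\varepsilon$, independent of $X$. Proposition \ref{rank}(a) with $V=H(X)$ shows that $H(X\cup\Pi)\ne0$ with positive probability. The configurations $X$ for which this event has positive probability over $\Pi$ form an invariant set, so by ergodicity they have full measure. Put $\Delta_t=\{z\in M:|z|\le t\}$. In what follows, $t$ and $R$ tend to $\infty$, or to $1$ in the disc. For almost every $X$ we can choose a realization of $\Pi$, disjoint from $X$, such that
\begin{equation}\label{eq:lln}
\#(\Pi\cap\Delta_t)/m(\Delta_t)\to\varepsilon
\end{equation}
and such that a nonzero holomorphic function $f\in H$ vanishes on $X\cup\Pi$.

Set $L(R)=\int_{1/2}^Rm(\Delta_t)\,dt/t$. In the three cases, up to an additive constant, $L(R)$ equals
\[
2R,\qquad \frac{\pi R^2}2,\qquad \frac12\log\frac1{1-R^2}.
\]
In the same three cases we have
\[
|f(z)|\le Ce^{\pi|\Im z|},\qquad |f(z)|\le Ce^{\pi|z|^2/2},\qquad \int_0^{2\pi}|f(Re^{i\theta})|^2d\theta\le\frac{C}{(1-R^2)^{s+1}} .
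\]
The last bound holds because the integral means increase with $R$. Since $D(\A_s)=s+1$ and the logarithm is concave, in every case
\[
\frac1{2\pi}\int_0^{2\pi}\log|f(Re^{i\theta})|\,d\theta\le D(H)L(R)+O(1).
\]
By Jensen's formula, the same bound holds for $\int_{1/2}^R\#((X\cup\Pi)\cap\Delta_t)\,dt/t$. Subtracting the contribution \eqref{eq:lln} of $\Pi$, we find that almost surely
\begin{equation}\label{eq:limsup}
\limsup_R A_R\le D(H)-\varepsilon,\qquad A_R=\frac1{L(R)}\int_{1/2}^R\#(X\cap\Delta_t)\frac{dt}t .
\end{equation}

We have $\E A_R=\rho$, so it remains to check uniform integrability. The variables $n_y=\#(X\cap B(y,1))$ are integrable and identically distributed, and
\[
\#(X\cap B_r)\le\frac1{m(B_1)}\int_{B_{r+1}}n_y\,dm(y).
\]
Each $\Delta_t$ with $t\ge1/2$ is a ball $B_r$, and $m(B_{r+1})\le Cm(B_r)$ for these balls. Hence $A_R$ is at most a constant times an average of the $n_y$ against a deterministic probability measure. By convexity, such averages are uniformly integrable. Therefore \eqref{eq:limsup} gives $\rho\le D(H)-\varepsilon$. \qed

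\subsection{Arbitrary spectra: proof of Theorem \ref{spectra}}

Let $q_n=t_nv_n$, where $v_n$ runs cyclically through the coordinate vectors and the numbers $t_n>0$ tend to zero. Given a finite measure $\mu_1$, define
\[
\mu_{n+1}=\mu_n+\mu_n(\cdot-q_n),\qquad H_n=\cE_{\mu_n}.
\]
These spaces increase and form a flexible sequence. Indeed, if $f\in H_n$ and $l\ge n$, then
\[
\bigl(e^{2\pi iq_l\cdot z}-e^{2\pi iq_l\cdot x}\bigr)f(z)\in H_{l+1},
\]
and for $y\ne x$ there are arbitrarily large $l$ with $q_l\cdot(y-x)\notin\Z$. We call $(H_n)$ the sequence \textit{generated} by $\mu_1$.

\medskip\noindent\textbf{Completeness for $\mu=\I_Sd\xi$.}
Suppose that $\mdim\PW_S(X)>0$, and fix $\varepsilon>0$. Put $S_1=S$ and $S_{n+1}=S_n\cup(S_n+q_n)$. Translation is continuous in $L^1$, so we can choose the $t_n$ successively so that $|S_{n+1}\setminus S_n|<2^{-n}\varepsilon$. Then $S'=\bigcup_nS_n$ satisfies $|S'|\le|S|+\varepsilon$.

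Since $\mu_n\le2^n\I_{S'}d\xi$, the sequence generated by $\mu$ lies in $\PW_{S'}$. By Lemma \ref{tail}, $X$ is almost surely free for $\PW_{S'}$. Proposition \ref{rank}(b) now gives
\[
0<\mdim\PW_S(X)\le\mdim\PW_{S'}(X)=|S'|-\rho\le|S|+\varepsilon-\rho .
\]
Letting $\varepsilon\to0$, we obtain $|S|-\rho\ge\mdim\PW_S(X)>0$. Hence $X$ is almost surely a uniqueness set for $\PW_S$ whenever $|S|\le\rho$.

\medskip\noindent\textbf{Completeness for singular $\mu$.}
The sequence generated by $\mu$ lies in $\cE_{\mu'}$, where $\mu'=\sum_n4^{-n}\mu_n$ is finite and singular. If $\cE_\mu(X)\ne0$ with positive probability, then by Lemma \ref{tail} the process is almost surely free for $\cE_{\mu'}$. This contradicts Proposition \ref{singular}(a).

\medskip\noindent\textbf{Completeness for general $\mu$.}
Let $\mu=w\,d\xi+\nu$, and suppose that $S=\{w>0\}$ satisfies $|S|\le\rho$. We have an orthogonal decomposition $\cE_\mu=\cE_{wd\xi}\oplus\cE_\nu$. Let $Q$ be the projection onto the first summand. The map
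\[
\Phi:\int hw\,e^{2\pi ix\cdot\xi}d\xi\longmapsto\int h\sqrt w\,e^{2\pi ix\cdot\xi}d\xi
\]
is unitary from $\cE_{wd\xi}$ onto $\PW_S$ and commutes with translations.

Put $V=\cE_\mu(X)$. By Proposition \ref{singular}(b), $\Phi QP_V$ almost surely vanishes on $\cE_\nu$. Thus $P_V\cE_\nu\subset V\cap\cE_\nu$, and this intersection is zero by the singular case. It follows that $V\subset\cE_{wd\xi}$ almost surely.

Suppose that $\mdim\Phi V>0$. Choose $n$ so large that $S_0=\{0<w\le n\}$ satisfies $|S\setminus S_0|<\mdim\Phi V$. By Proposition \ref{rank}(c), $\Phi V\cap\PW_{S_0}\ne0$ with positive probability. Since $w$ is bounded on $S_0$, the map $\Phi^{-1}$ sends $\PW_{S_0}$ into itself. So $\PW_{S_0}(X)\ne0$ with positive probability, although $|S_0|\le\rho$. This contradicts the first case. Hence $V=0$ almost surely.

\medskip\noindent\textbf{Minimality and incompleteness.}
Let $\sigma(\mu)>\rho$. Choose $\delta>0$ and a set $S\subset\{w\ge\delta\}$ with $\rho<|S|<\infty$, so that $\PW_S\subset\cE_\mu$. This time put $S_1=S$ and $S_{n+1}=S_n\cap(S_n-q_n)$, and take the $t_n$ so small that $S''=\bigcap_nS_n$ has measure greater than $\rho$.

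Almost surely, $X$ is not a uniqueness set for $\PW_{S''}$, so the system is incomplete. By induction, $S''+\sum_{n\in I}q_n\subset S$ for every finite set $I$ of indices. Hence the sequence generated by $\I_{S''}d\xi$ lies in $\PW_S$. By Lemma \ref{tail}, $X$ is almost surely free for $\PW_S$, and therefore for $\cE_\mu$. \qed

\subsection{Several variables: proof of Theorem \ref{several}}

Multiplication by $z_j-x_j$ preserves $\A_s$ and maps $\F_\alpha$ into $\F_{\alpha'}$ for every $\alpha'>\alpha$. Hence the constant sequence $H_n=\A_s$ is flexible, and so is $H_n=\F_{\alpha_n}$ for any strictly increasing sequence $(\alpha_n)$.

Suppose that $\mdim H(X)>\varepsilon>0$. Let $Y=X\cup\Pi$, where $\Pi$ is an independent Poisson process of intensity $\varepsilon$. By Proposition \ref{rank}(a), $H(Y)\neq0$ with positive probability. The process $Y$ is tail trivial. Indeed, for events $A$ and $A'$ determined by $X$ and $\Pi$, respectively, reverse martingale convergence gives
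\[
\P(A\cap A'\mid X\setminus B_r,\ \Pi\setminus B_r)=\P(A\mid X\setminus B_r)\,\P(A'\mid\Pi\setminus B_r)\to\P(A\cap A').
\]
So a tail event of $Y$ is independent of all the events $A\cap A'$, and hence of itself.

We apply Lemma \ref{tail} and then Proposition \ref{rank}(b). In the Bergman case, $Y$ is almost surely free for $H$, so $\rho+\varepsilon\le D(H)$. In the Fock case, take any $\alpha>1$ and $1=\alpha_1<\alpha_2<\dots<\alpha$. Then $Y$ is almost surely free for $\F_\alpha$, so $\rho+\varepsilon\le\alpha^d$. Letting $\alpha\to1$, we again get $\rho+\varepsilon\le D(H)$. This proves uniqueness for $\rho\ge D(H)$.

For $\rho<D(H)$, non-uniqueness has already been established. Freeness follows from Lemma \ref{tail} applied to $X$. In the Fock case we take $\rho^{1/d}<\alpha_1<\alpha_2<\dots<1$. \qed

\section{The mean dimension}\label{sec:dim}
\subsection{A transport identity}

We use the mass transport principle in a continuous form, as in Benjamini and Schramm \cite{BS}: a $\sigma$-finite measure $\Lambda$ on $M\times M$ that is invariant under the diagonal action of $G$ satisfies
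\begin{equation}\label{eq:mtp}
\Lambda(B_1\times M)=\Lambda(M\times B_1).
\end{equation}
To see this, put $\varphi(x,y)=\Lambda(B(x,1)\times B(y,1))$. After multiplication by $m(B_1)$, the two sides become $\int\varphi(0,y)dm(y)$ and $\int\varphi(y,0)dm(y)$. For translations we have $\varphi(0,y)=\varphi(-y,0)$. In the ball we have $\varphi(0,y)=\varphi(y,0)$, because an automorphism interchanges $0$ and $y$.

Let $H$ be an invariant space, not necessarily of $L^2$ type. Let $K$ be one of the following spaces:
\begin{itemize}
\item $\ell^2(Y)$ for a stationary process $Y$, with $\eta$ the counting measure on $Y$ and $\kappa_y=\delta_y$;
\item a space $\PW_S$, with $\eta=m$ and $\kappa_y$ its reproducing kernels.
\end{itemize}
Let $J_\omega:H\to K$ be a measurable family of contractions with $J_{g\omega}U_g=U_gJ_\omega$. In the first case $Y$ is part of $\omega$, and $U_g:\ell^2(Y)\to\ell^2(gY)$ is given by the same formula as on $H$.

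Put $u_y=J^*\kappa_y\in H$. Then $|u_y(x)|=|(Jk_x)(y)|$, so $\int|u_y(x)|^2d\eta(y)=\|Jk_x\|^2$. The measure
\[
\Lambda(A\times A')=\E\int_A\int_{A'}|u_y(x)|^2\,d\eta(y)\,dm(x)
\]
is diagonally invariant, and its first marginal is $\E\|Jk_0\|^2\cdot m$. Therefore \eqref{eq:mtp} gives
\begin{equation}\label{eq:transport}
\E\|Jk_0\|^2=\frac1{m(B_1)}\,\E\int_{B_1}\|u_y\|^2_{L^2(m)}\,d\eta(y).
\end{equation}

\subsection{Restriction to a configuration: proof of Proposition \ref{rank}}\label{sec:restr}

Consider the operator $Tf=(P_Vf)|_Y$, defined on those $f\in H$ for which $Tf\in\ell^2(Y)$. It is closed, because convergence in $H$ implies pointwise convergence. Regard it as a densely defined operator on the closure $\mathcal D$ of its domain. Take the polar decomposition $T=J|T|$ and extend $J$ by zero on $\mathcal D^\perp$. By uniqueness of the polar decomposition, $J_{g\omega}U_g=U_gJ_\omega$.

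We check that $J$ is measurable. The bounded operators
\[
A_nf=\sum_{y\in Y\cap B_n}\langle f,P_Vk_y\rangle P_Vk_y
\]
are measurable, and their quadratic forms increase to the closed form $\|Tf\|^2$. By the monotone convergence theorem for forms \cite{Simon}, for each $\varepsilon>0$ the operators $(\varepsilon+A_n)^{-1}$ converge strongly to $(\varepsilon+T^*T)^{-1}$ on $\mathcal D$ and to zero on $\mathcal D^\perp$. Hence
\[
(Jf)(y)=\lim_{\varepsilon\to0}\lim_{n\to\infty}\langle(\varepsilon+A_n)^{-1/2}f,P_Vk_y\rangle ,
\]
which is measurable. So far, $H$ may be any invariant space.

Now let $H$ be of $L^2$ type and let $Y$ be independent of $V$. For fixed $f\in H$,
\[
\E\sum_{y\in Y}|(P_Vf)(y)|^2=\rho\,\E\|P_Vf\|^2<\infty .
\]
Applying this to a countable dense set of vectors, we see that $\mathcal D=H$ almost surely. Since $\ker T=V^\perp\oplus V(Y)$, we have $J^*J=P_V-P_{V(Y)}$. Identity \eqref{eq:transport} becomes
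\[
\mdim V-\mdim V(Y)=\frac1{m(B_1)}\,\E\sum_{y\in Y\cap B_1}\|J^*\delta_y\|^2 .
\]
Each summand is at most $1$, which proves (a). If $V=H$ and $Y$ is free for $H$, then the range of $T$ contains every $\delta_y$. In that case $J^*$ is an isometry and each summand equals $1$, which proves (b).

For (c), let $T$ be $P_V$ followed by the orthogonal projection onto $K=\PW_{S\setminus S_0}$, and again write $T=J|T|$. Now $J^*J=P_V-P_{V\cap\PW_{S_0}}$ and $\|u_y\|^2\le\|\kappa_y\|^2=|S\setminus S_0|$. Thus \eqref{eq:transport} gives the claim. \qed

\subsection{Singular spectra: proof of Proposition \ref{singular}}

A finite complex measure with square integrable Fourier transform is absolutely continuous. Hence $\cE_\nu\cap L^2(m)=\{0\}$. The left-hand side of \eqref{eq:transport} is at most $\|k_0\|^2<\infty$. So for $H=\cE_\nu$ we almost surely have $u_y=0$ for $\eta$-almost every $y\in B_1$. Both sides of \eqref{eq:transport} therefore vanish. By stationarity, $Jk_x=0$ almost surely for each $x$, so $J=0$ almost surely.

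With $K=\PW_S$ this is (b). For (a), take the operator $J:\cE_\nu\to\ell^2(Y)$ constructed in Subsection \ref{sec:restr}, with $V=\cE_\nu$. If $Y$ is free, then $J^*$ is an isometry, so $J\ne0$ whenever $Y$ is nonempty. This is a contradiction. \qed

\section{Tail triviality: proof of Lemma \ref{tail}}\label{sec:tail}

Let $N(X)$ be the set of points $y\in M$ for which some $f\in\bigcup_nH_n$ satisfies $f(y)\ne0$ and vanishes at all but finitely many points of $X$. This set is open, and $N(gX)=gN(X)$ for every $g\in G$.

Fix a closed ball $B$. We claim that $\{B\subset N(X)\}$ is a tail event. Let $k^n_y$ be the reproducing kernels of $H_n$, and put
\[
\varphi_l(y)=\sum_{n=1}^l\bigl\|P_{H_n(X\setminus B_l)}k^n_y\bigr\| .
\]
The function $\varphi_l$ is continuous in $y$ and is a measurable function of $X\setminus B_l$. It increases with $l$, and $N(X)=\bigcup_l\{\varphi_l>0\}$. By compactness, $\{B\subset N(X)\}$ is the increasing union of the events $\{\min_B\varphi_l>0\}$. This union can be started at any index $l$, which proves the claim.

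By hypothesis, $N(X)$ is nonempty with positive probability. A nonempty open set contains a closed ball of positive radius from a fixed countable family. So $\P(B\subset N(X))>0$ for some deterministic ball $B$, and by tail triviality this probability equals one. By stationarity, the same holds for every ball $gB$. Countably many of these balls cover $M$. Hence $N(X)=M$ almost surely.

Now let $y\in X$. Since $y\in N(X)$, some $f\in\bigcup_nH_n$ with $f(y)\ne0$ vanishes on $X\setminus\{y\}$ except at finitely many points. Applying flexibility once for each exceptional point gives the required function. \qed

\section{The excess: proof of Theorem \ref{excess}}

By Theorem \ref{one} we may work on the invariant event $H(X)=0$, where $H$ is $\PW$ or $\F$. On this event,
\begin{equation}\label{eq:dimone}
\dim H(X\setminus\{x\})\le1\quad\text{for every }x\in X .
\end{equation}

\subsection{Bernstein spaces}

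Let $W(X)$ be the space of entire functions of exponential type at most $\pi$ that vanish on $X$ and tend to zero at infinity along $\R$. Let $x_0$ be the smallest nonnegative point of $X$. Division by $z-x_0$ embeds $W(X)$ into $\PW(X\setminus\{x_0\})$. By \eqref{eq:dimone}, $W(X)$ has dimension at most one, and a generator $f$ can be chosen measurably on the invariant event $W(X)\ne0$.

On this event, let $a(X)$ be the leftmost point at which $|f|$ attains its maximum on $\R$. Then $a(X+t)=a(X)+t$. The distribution of $a(X)$ is thus a finite translation-invariant measure on $\R$, so it is zero. Hence $W(X)=0$ almost surely. By the Plancherel--P\'olya inequality, functions in $\mathcal B^p$ with $p<\infty$ tend to zero along $\R$. So $X$ is a uniqueness set for all these spaces.

Suppose that a nonzero $f\in\mathcal B^p$ vanishes on $X\setminus\{x_1,\dots,x_j\}$, and put $F(z)=f(z)\prod_l(z-x_l)$. Counting multiplicities, $F$ has fewer than $j$ zeros besides one at each point of $X$. Otherwise we could divide out $j$ of them and obtain a nonzero element of $\mathcal B^p$ vanishing on $X$.

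The function $F$ has exponential type and polynomial growth on $\R$, so it belongs to the Cartwright class. Such a function equals $cz^ne^{ibz}$, with $b$ real, times the principal value product over its nonzero zeros \cite[Lecture 17]{Levin}. Therefore $G_X$ exists and $F(z)=P(z)e^{ibz}G_X(z)$ for a nonzero polynomial $P$. It follows that $(1+|t|)^{-j}G_X(t)\in L^p(\R)$.

Conversely, $X$ has density one on each half-line by the ergodic theorem. For such a set, $G_X$ has exponential type $\pi$ whenever it exists \cite[Section 2]{BSZ}. If $(1+|t|)^{-j}G_X(t)\in L^p(\R)$, then $G_X(z)/\prod_l(z-x_l)$ belongs to $\mathcal B^p$. This proves (a).

\subsection{Deleting one point in the plane}

Now let $W(X)$ be the space of entire functions $F$ that vanish on $X$ and satisfy
\begin{equation}\label{eq:weighted}
\int_\C\frac{u(z)^2}{1+|z|^2}\,dm(z)<\infty,\qquad u(z)=|F(z)|e^{-\pi|z|^2/2}.
\end{equation}
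For every $x\in X$, division by $z-x$ is an isomorphism of $W(X)$ onto $\F(X\setminus\{x\})$. The map $F(z)\mapsto e^{\pi\bar az-\pi|a|^2/2}F(z-a)$ takes $W(X)$ onto $W(X+a)$ and translates $u$ by $a$.

Suppose that (b) fails. By ergodicity and \eqref{eq:dimone}, $W(X)$ is almost surely one-dimensional. Thus $X$ determines $u$ measurably, up to a positive factor. The probability $\P(u(z)=0)$ does not depend on $z$, and $u$ has countably many zeros, so $u(0)>0$ almost surely. By stationarity,
\[
\P\bigl(u(z)\ge u(0)\bigr)=\P\bigl(u(0)\ge u(-z)\bigr)\ge1-\P\bigl(u(-z)\ge u(0)\bigr).
\]
Put $A=\{z:u(z)\ge u(0)\}$ and $d\lambda=(1+|z|^2)^{-1}dm$. The last inequality gives
\[
\E\,\frac{\lambda(A\cap B_R)}{\lambda(B_R)}\ge\frac12\quad\text{for every }R>0.
\]
On the other hand, \eqref{eq:weighted} gives $\lambda(A)<\infty$ almost surely, while $\lambda(B_R)\to\infty$. By bounded convergence the expectation tends to zero. This contradiction proves (b).

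\subsection{The Ginibre process}

Rescale the plane so that the Fock weight is $e^{-|z|^2}$. The Ginibre process is then the limit in law of the ensembles $\{x_1,\dots,x_N\}$ with density
\[
\frac1{\pi^NN!\prod_{j=0}^{N-1}j!}\prod_{j<l}|x_j-x_l|^2\prod_je^{-|x_j|^2}.
\]
Write $p_N(z)=\prod_j(1-z/x_j)=\sum_kc_kz^k$, and put $Q=\sum_{k\ge1}(k-1)!\,|c_k|^2/k$. Integration in polar coordinates gives
\begin{equation}\label{eq:norm}
\frac1\pi\int_\C\frac{|p_N(z)|^2e^{-|z|^2}}{(1+|z|^2)^2}\,dm(z)\le1+2Q .
\end{equation}
We show that $\E\sqrt Q$ is bounded uniformly in $N$.

Fix $L\in\{2,4,8,\dots\}$, and let $Q_L$ be the part of the sum $Q$ with $L/2\le k<L$. Set
\[
\psi(t)=\min(1,t/L)^{1/2},\qquad\Psi=\prod_{j=1}^N\psi(|x_j|^2),\qquad h_j=\int_0^\infty t^{j-1}\psi(t)e^{-t}dt .
\]
Let $\gamma_j$ be a gamma variable with shape $j$ and scale $1$. Monomials are orthogonal with respect to every radial weight. Expanding the Vandermonde determinant, as in Kostlan \cite{Kostlan}, we get
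\[
\E\Psi^{\pm1}=\prod_{j=1}^N\E\bigl[\psi(\gamma_j)^{\pm1}\bigr].
\]
Next, the product $c_k\prod_jx_j\prod_{j<l}(x_l-x_j)$ equals, up to sign, $\det(x_j^n)$ with $n$ ranging over $\{0,\dots,N\}\setminus\{k\}$. The same orthogonality therefore gives, for $1\le k\le N$,
\[
\E\bigl[|c_k|^2\Psi\bigr]=\frac{\prod_{0\le n\le N,\ n\ne k}h_n}{\prod_{j=0}^{N-1}j!}=\frac{h_0}{h_k}\,\E\Psi .
\]
We have $h_0\le\sqrt{\pi/L}$. For $k\ge L/2$, the Paley--Zygmund inequality gives
\[
\frac{h_k}{(k-1)!}=\E\psi(\gamma_k)\ge\frac12\,\P(\gamma_k\ge k/2)\ge\frac1{16}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:block}
\bigl(\E\sqrt{Q_L}\bigr)^2\le\E[Q_L\Psi]\;\E\Psi^{-1}\le CL^{-1/2}\prod_{j=1}^Na_j,\qquad a_j=\E\psi(\gamma_j)\,\E\frac1{\psi(\gamma_j)}\ge1 .
\end{equation}

Let $\gamma_j'$ be an independent copy of $\gamma_j$. Then $a_j=\E\cosh(\log\psi(\gamma_j)-\log\psi(\gamma_j'))$. Since $\log\psi(t)$ is $\frac12$-Lipschitz in $\log t$,
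\[
a_j\le\E\gamma_j^{1/2}\,\E\gamma_j^{-1/2}=\frac{\Gamma(j+\frac12)\Gamma(j-\frac12)}{\Gamma(j)^2}=1+\frac1{4j}+O(j^{-2}).
\]
Hence $\prod_{j\le4L}a_j\le CL^{1/4}$. For $j>4L$ we use $\psi\le1$ and $1/\psi(t)\le1+(L/t)^L$, which give
\[
\sum_{j>4L}(a_j-1)\le\sum_{j>4L}L^L\,\E\gamma_j^{-L}\le\sum_{j>4L}\Bigl(\frac L{j-L}\Bigr)^L\le1 .
\]
Thus \eqref{eq:block} yields $\E\sqrt{Q_L}\le CL^{-1/8}$. Summing over dyadic $L$, we obtain $\sup_N\E\sqrt Q<\infty$.

For $b>0$, let $\mathcal C_b$ be the set of configurations on which some entire function $F$ vanishes, subject to $F(0)=1$ and
\[
\int_\C|F(z)|^2e^{-|z|^2}(1+|z|^2)^{-2}dm(z)\le b .
\]
By Montel's theorem and Fatou's lemma, $\mathcal C_b$ is closed in the vague topology. By \eqref{eq:norm} and Markov's inequality, every finite ensemble belongs to $\mathcal C_b$ with probability at least $1-Cb^{-1/2}$. By the portmanteau theorem, so does the Ginibre process. Letting $b\to\infty$, we find that such a function $F$ exists almost surely for some finite $b$.

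For any two distinct points $x,x'\in X$, the function $F(z)/((z-x)(z-x'))$ is then a nonzero element of the Fock space vanishing on $X\setminus\{x,x'\}$. Together with (b), this proves (c). \qed

\end{document}
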